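# Optimal presentations of Cartesian subgroups and the Bestvina–Davis examples

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vylegzhanin bounded the number of relations of the Cartesian subgroup of a graph product, from above by ranks of fundamental groups and from below by homology. We improve the upper bound for all flag complexes. We show that the lower bound is attained for every flag complex that embeds in $S^3$, and for a class of 2-complexes containing every finite connected 2-dimensional homotopy type. The same method shows that every Coxeter group of virtual cohomological dimension 2 with 2-dimensional nerve has a finite-index subgroup of geometric dimension 2. This applies to the Bestvina–Davis candidates for counterexamples to the Eilenberg–Ganea conjecture.

## 1. Introduction

Let $K$ be a flag complex on $[m]$ and let $G_1,\dots,G_m$ be nontrivial finite groups. The *Cartesian subgroup* $C=\mathrm{Cart}(\underline G,K)$ is the kernel of the map from the graph product of the $G_i$ over $K^{(1)}$ to $\prod G_i$. If all $G_i=\mathbb Z/2$, it is the commutator subgroup of the right-angled Coxeter group of $K$.

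Write $K_J$ for the full subcomplex on $J\subset[m]$, and $\Pi(K_J)$ for the free product of the fundamental groups of its components. Put $n_J=\prod_{j\in J}(|G_j|-1)$, and let $d(\cdot)$ denote the least number of generators. Define
$$N=\sum_J n_J\,\tilde b_0(K_J),\qquad M^+=\sum_J n_J\,d(\Pi(K_J)),\qquad M^-=d\Big(\bigoplus_J H_1(K_J;\mathbb Z)^{n_J}\Big).$$

### Previous results

Panov and Veryovkin [PV2] proved that $d(C)=N$. The main theorem of Vylegzhanin [V, Theorem 1.1], which develops an approach of Li Cai, gives a presentation of $C$ with $N$ generators and $M^+$ relators. By [V, Theorem 1.2], every finite presentation of $C$ satisfies
$$\#\text{relators}\ge M^-,\qquad \#\text{relators}-\#\text{generators}\ge M^--N. \tag{1}$$
We therefore call a presentation with $N$ generators and $M^-$ relators *optimal*.

The two bounds agree if all components of all $K_J$ have free or free abelian fundamental groups, and for full subcomplexes of closed oriented surfaces [V]. They disagree as soon as one of these fundamental groups needs more generators than its abelianization. I know of no later improvement of these general bounds.

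A special case is an old problem. Let $K$ be a flag triangulation of an acyclic, non-simply connected 2-complex, such as a spine of the Poincaré homology sphere. The torsion-free finite-index subgroups of its right-angled Coxeter group $W$ have cohomological dimension 2. Bestvina and Davis proposed them as possible counterexamples to the Eilenberg–Ganea conjecture [Be], [Da, §8.5].

Bestvina's construction (see [Be, PP]) yields a 2-dimensional classifying space if $K$ embeds in a contractible 2-complex. For the Poincaré spine it cannot work, because $W$ has no 2-dimensional classifying space for proper actions [BLN]. Leary and Petrosyan still treat $[W,W]$ as a candidate in [LP, §5.6]. The recent counterexample to the Eilenberg–Ganea conjecture in [O] is a Bestvina–Brady group over such a complex. It is not finitely presented and does not decide the Coxeter case.

### New results

The *weight* $\operatorname{wt}(G)$ is the least number of normal generators of $G$. Let $\Pi_n$ be the free product of $n_J$ copies of $\Pi(K_J)$ for every $J$ with $|J|=n$, and put
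$$M^{\rm wt}=\sum_{n=1}^m\operatorname{wt}(\Pi_n)\le M^+ .$$

**Theorem A.** *Let $K$ be any flag complex. There is a presentation $C=F/R$, with $F$ free of rank $N$, such that:*

1. *$R$ is normally generated by $M^{\rm wt}$ elements.*
2. *The least number of generators of the relation module $R/[R,R]$ is exactly $M^-$.*
3. *If $K$ has a PL embedding in $S^3$, then $M^{\rm wt}=M^-$, so $C$ has an optimal presentation.*

For example, part 3 applies to flag triangulations of knot exteriors, where $M^+-M^-\ge n_{[m]}(d(\pi_1K)-1)$.

If $K$ is acyclic but not simply connected, then $M^{\rm wt}>M^-$, so a different idea is needed. A *triangulation* of a finite 2-dimensional CW complex $L$ will mean one in which $L^{(1)}$ is a subcomplex. Consider the following condition.

> $(*)$ There is a prime $p$ such that, for every subcomplex $L'\subset L$, the group $H_1(L';\mathbb Z)$ is torsion-free or has an element of order $p$.

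**Theorem B.** *Let $L$ be a finite 2-complex with $k$ two-cells that satisfies $(*)$. Let $q=\max|G_i|$, and put $\kappa=1$ if $q=2$ and $\kappa=q^{q^2}$ otherwise. Let $K$ be a flag triangulation of $L$ with at least $k\kappa$ vertices in each open 2-cell. Then $C$ has an optimal presentation. If $H^2(L;\mathbb Z)=0$, this presentation is aspherical.*

There is no hypothesis on fundamental groups. The condition on $K$ holds after sufficiently many barycentric subdivisions. Condition $(*)$ is automatic when $H^2(L;\mathbb Z)=0$, since then $H^2$ vanishes for all subcomplexes.

Every finite connected 2-complex is homotopy equivalent to one satisfying $(*)$. To see this, use Nielsen moves to put the exponent-sum matrix of a presentation in Smith normal form, and let $p$ divide its first entry greater than 1, if there is one. The number of relators saved relative to [V] is at least
$$\big(d(\pi_1L)-d(H_1L)\big)\prod_i(|G_i|-1).$$

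**Theorem C.** *Let $W$ be a finitely generated Coxeter group, not necessarily right-angled, whose nerve $K$ satisfies $\dim K\le2$ and $H^2(K;\mathbb Z)=0$.*

1. *Some finite-index subgroup of $W$ has a finite aspherical presentation.*
2. *If $K$ triangulates a CW complex with at most eight 2-cells, then every torsion-free finite-index subgroup of $W$ has a finite aspherical presentation.*

For $\dim K\le 2$, the condition $H^2(K;\mathbb Z)=0$ is equivalent to $\operatorname{vcd}W\le2$ [Da, §8.5]. Part 2 covers every flag triangulation of the dodecahedral spine of the Poincaré sphere, which has six 2-cells. It also covers every flag triangulation of the two-relator complex used in [O]. In these cases $[W,W]$ has geometric dimension 2.

I do not prove that every Cartesian subgroup has an optimal presentation. By Theorem A(2), an exception would have a relation gap. Relation gaps have recently been found for groups with torsion [BBMN].

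## 2. Twisted presentations

We add new generators at some vertices of a 3-complex and insert their powers into the boundary words of the 2-cells. The 3-cells then force the new generators to be trivial. Each vertex carries at most one new generator, so the computation there takes place in a cyclic group. This is why cohomology of $K$, rather than its fundamental group, controls the outcome.

Let $X$ be a finite connected regular CW complex of dimension at most 3 whose cells are simple polytopes. Suppose that each $n$-cell has a *type*, which is a simplex of $K$ with $n$ vertices. Suppose also that, at each vertex of a cell of type $\sigma$, each subset of $\sigma$ is the type of exactly one face through that vertex.

Choose a maximal tree in $X^{(1)}$. Label its edges by 1, and orient and label the other edges by distinct generators. Choose in addition:

- a set $D$ of *deleted* 2-cells;
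- a set $H$ of vertices, called *hosts*;
- for each $w\in H$, a new generator $z_w$ and a simplicial cochain $\varphi_w\in C^1(K;\mathbb Z)$.

For $w\notin H$ put $z_w=1$ and $\varphi_w=0$.

The *twisted word* of a 2-cell is obtained by reading its boundary and inserting $z_w^{\varphi_w(i,j)}$ whenever we enter a vertex $w$ along an edge of type $i$ and leave along one of type $j$. Since $\varphi_w(j,i)=-\varphi_w(i,j)$, it is well defined up to cyclic permutation and inversion.

Let $\mathcal P$ be the presentation on the edge generators and the $z_w$ whose relators are the twisted words of the undeleted 2-cells. Let $Q$ be the group it presents. Write $\chi(\mathcal P)=1-\#\text{generators}+\#\text{relators}$. If $X$ has $c_3$ three-cells, then
$$\chi(\mathcal P)=\chi(X)+c_3-|D|-|H|. \tag{2}$$
If all $z_w$ and the twisted words of all deleted cells are trivial in $Q$, then $Q=\pi_1X$.

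For a 3-cell of type $\tau$ and one of its vertices $w$, call $z_w^{\delta\varphi_w(\tau)}$ the *corner term*. It is defined up to inversion.

**Lemma 1.** *Consider the twisted words of the 2-faces of a 3-cell, together with its corner terms. If all but one of these are trivial in $Q$, so is the last.*

*Proof.* Truncate the polytope at all its vertices. Keep the labels of the old edges. In the new triangle at $w$, label the side running from the old edge of type $i$ to the old edge of type $j$ by $z_w^{\varphi_w(i,j)}$. The boundary words of the faces are exactly the listed elements. In a cellulated 2-sphere, the boundary of one face lies in the normal closure of the boundaries of the others. ∎

A *tree of cells* is a set of 3-cells together with a set of *connecting* 2-cells, each a face of exactly two of these 3-cells, such that the resulting graph is a tree.

**Lemma 2.** *In a tree of cells, suppose that the twisted words of all non-connecting 2-faces are trivial in $Q$. Suppose also that all corner terms are trivial, except possibly at one corner of one cell. Then that corner term and the twisted words of all connecting cells are trivial.*

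*Proof.* Root the tree at the exceptional cell, if there is one. Apply Lemma 1 successively from the leaves to the root. ∎

**Lemma 3.** *Let $X$ be a finite aspherical complex of dimension at most 3. A finite presentation $\mathcal P$ of $G=\pi_1X$ with $\chi(\mathcal P)=\chi(X)$ is aspherical.*

*Proof.* Let $Y$ be the presentation complex. Schanuel's lemma, applied to the chain complexes of the universal covers, gives
$$\pi_2Y\oplus C_2\tilde X\oplus C_1\tilde Y\oplus C_0\tilde X\cong C_3\tilde X\oplus C_2\tilde Y\oplus C_1\tilde X\oplus C_0\tilde Y .$$
As $\chi(X)=\chi(Y)$, this reads $\pi_2Y\oplus(\mathbb ZG)^a\cong(\mathbb ZG)^a$ for some $a$. By Kaplansky's theorem (see [Mo]), a one-sided inverse of a square matrix over $\mathbb ZG$ is two-sided. Hence $\pi_2Y=0$, and the 2-complex $Y$ is aspherical. ∎

## 3. Proof of Theorem C

Let $\Gamma\le W$ be torsion-free of finite index, and let $X$ be the quotient of the Davis complex by $\Gamma$. It is a finite $K(\Gamma,1)$ [Da, Chapters 7 and 8]. Its vertex set is $\Gamma\backslash W$. Its cells of type $\sigma$ are Coxeter polytopes and correspond to the orbits of the finite subgroup $W_\sigma$, which acts freely on $\Gamma\backslash W$. Thus §2 applies, and every vertex lies in exactly one cell of each type.

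Since $H^2(K;\mathbb Z)=0$, each oriented triangle $\tau$ has a cochain $\varphi^\tau$ whose coboundary is 1 on $\tau$ and 0 on all other triangles.

**Patches.** We partition the triangles of $K$ into *patches* $P_1,\dots,P_k$, and choose edge sets $E_j$, so that no edge of $E_j$ lies in a triangle of an earlier patch. Each patch is of one of two kinds.

- *Free:* $P_j$ is one triangle and $E_j$ consists of one of its edges.
- *Ordinary:* each edge of $E_j$ lies in exactly two triangles of $P_j$, and these adjacencies connect $P_j$.

Let $W_j\le W$ be generated by the vertices of the triangles in $P_j$. We also arrange that
$$\text{for ordinary }P_j,\text{ every }W_j\text{-orbit in }\Gamma\backslash W\text{ has at least }k\text{ points.} \tag{3}$$

For part 2, let $P_j$ consist of the triangles in the $j$-th 2-cell, and let $E_j$ be its interior edges. All patches are ordinary. Every orbit has at least $|W_\tau|\ge8\ge k$ points, so (3) holds for every $\Gamma$.

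For part 1, note that $H_2(K;\mathbb Q)=0$. Any $t\ge1$ triangles therefore have linearly independent boundary cycles, and so cover more than $t$ edges. Hence some edge lies in exactly one or two of them. Starting with all triangles, take such an edge and its one or two triangles as the last patch. Remove these triangles and repeat.

In this construction an ordinary patch has four vertices. They do not span a simplex, so $W_j$ is infinite. As $W$ is finitely generated and linear over $\mathbb R$, it is residually finite and virtually torsion-free. Choose $\Gamma$ normal, with each of these infinite subgroups having image of order at least $k$ in $W/\Gamma$. Then (3) holds.

**Deleted cells and hosts.** For a free patch $\{\tau\}$ with edge $e$, delete one face of type $e$ from each 3-cell of type $\tau$.

For an ordinary patch $P_j$, form the graph whose vertices are the 3-cells with types in $P_j$ and whose edges are the 2-cells with types in $E_j$. Delete the 2-cells of a spanning tree in each component.

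The 3-cells with types in $P_j$ that contain a given vertex of $X$ all lie in one component. So the components partition the vertices of $X$ into $W_j$-invariant sets. By (3), each component contains at least $k$ vertices of $X$. As $j$ varies, each vertex lies in at most $k$ components. Hall's marriage theorem therefore selects one vertex from every component, all distinct. These are the hosts. Fix $\tau_j\in P_j$, and give the hosts selected for $P_j$ the cochain $\varphi^{\tau_j}$.

**Verification.** We show by induction on $j$ that the new generators and deleted words belonging to $P_j$ are trivial in $Q$. A 3-cell with type in $P_j$ has no face deleted for a later patch. Faces deleted for earlier patches have trivial words by induction.

If $P_j$ is free, all corner terms of its cells are trivial, and Lemma 1 applies. If $P_j$ is ordinary, each component has exactly one possibly nontrivial corner term. It is $z_w^{\pm1}$, at the host $w$ of that component, in the cell of type $\tau_j$. So Lemma 2 applies.

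Thus $Q=\Gamma$. By construction $|D|+|H|=c_3$, so (2) and Lemma 3 show that $\mathcal P$ is aspherical. ∎

## 4. Cartesian subgroups and the proof of Theorem A

### A cubical model

Let $V=\prod G_i$. For $v\in V$ put $J(v)=\{i:v_i\ne1\}$ and $K_v=K_{J(v)}$. Write $v\setminus\sigma$ for the result of replacing the coordinates in $\sigma$ by 1.

From now on, $X$ is the cube complex with one cube $[v,\sigma]$ for each $v\in V$ and $\sigma\in K_v$. This cube has type $\sigma$, *top vertex* $v$, and vertices $v\setminus\sigma'$ for $\sigma'\subset\sigma$.

Equivalently, $X$ is the polyhedral product of the pairs $(T_i,G_i)$, where $T_i$ is the star with vertex set $G_i$ and centre 1. Since $(T_i,G_i)\simeq(EG_i,G_i)$, the complex $X$ is a $K(C,1)$ by [PV1, Theorem 3.2]. Its homology is computed in [V, §3.2]:
$$H_n(X;\mathbb Z)\cong\bigoplus_{v\in V}\tilde H_{n-1}(K_v;\mathbb Z). \tag{4}$$
In particular $H_1(X)\cong\mathbb Z^N$ and $d(H_2(X))=M^-$.

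Label the edge from $v\setminus i$ to $v$ by $y_{v,i}$. The edges with $i=\max J(v)$ form a maximal tree, and their labels are set equal to 1. Choose a *root* in each component of $K_v$, one root being $\max J(v)$. The letters $y_{v,r}$ for the other roots $r$ are the *root generators*. There are $N$ of them.

The definition of $\mathcal P$ uses only the 2-skeleton, so it makes sense in any dimension. The twisted relation of the square $[v,\{i,j\}]$ has the form
$$y_{v,i}^{-1}A_v(i,j)\,y_{v,j}=z_v^{\varphi_v(i,j)}. \tag{5}$$
Here $A_v(i,j)=A_v(j,i)^{-1}$ is read along the path $v\setminus i\to v\setminus\{i,j\}\to v\setminus j$, including the insertions at these three corners. It involves only letters indexed by vertices of smaller support. Extend $A_v$ multiplicatively, and $\varphi_v$ additively, to edge paths in $K_v$.

Let $\Delta_v$ be the graph on $J(v)$ whose edges $e$ are those for which $[v,e]$ is an undeleted square.

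**Lemma 4.** *Suppose that $\Delta_v$ has the same components as $K_v$. Tietze transformations preserving $\chi(\mathcal P)$ eliminate all $y_{v,i}$ with $i$ not a root, and replace the relations (5) at $v$ by*
$$y_{v,r}^{-1}A_v(\gamma)\,y_{v,r}=z_v^{\varphi_v(\gamma)}, \tag{6}$$
*where $r$ runs over the roots and $\gamma$ over any chosen free basis of $\pi_1(\Delta_v,r)$. If $\varphi_v$ takes the value 1 on a loop in $\Delta_v$, then $z_v$ can also be eliminated.*

*Proof.* Use the relations (5) along a spanning forest to eliminate the non-root letters. Each remaining relation becomes (6) for the corresponding fundamental loop. Both sides of (6) are homomorphisms in $\gamma$, so we may pass to any other free basis.

Under the last hypothesis, Nielsen moves give a basis containing a loop $\gamma$ with $\varphi_v(\gamma)=1$. Its relation (6) expresses $z_v$ as a word in other generators. ∎

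### Proof of Theorem A

**Part 1.** Take $D=H=\varnothing$. Let $C_n$ be the fundamental group of the subcomplex of cubes $[v,\sigma]$ with $|J(v)|\le n$. By Lemma 4, $C_n$ is obtained from $C_{n-1}$ as follows. For each $v$ with $|J(v)|=n$, adjoin the root generators at $v$, and kill $A_v(\gamma)$ for all loops $\gamma$ in $K_v$ based at roots.

If $\gamma$ is the boundary of a triangle $\tau\in K_v$, then $A_v(\gamma)$ bounds the union of the three faces of $[v,\tau]$ that miss $v$. It is therefore already trivial in $C_{n-1}$. So the $A_v$ together define a homomorphism $\Pi_n\to C_{n-1}$, and we have to kill its image. For this, $\operatorname{wt}(\Pi_n)$ relators suffice. Summing over $n$ proves part 1, with $F$ free on the root generators.

**Part 2.** Let $U_n\subset R/[R,R]$ be the submodule generated by the relators of the first $n$ stages. By the above, $U_n/U_{n-1}$ is generated as a module by a homomorphic image of
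$$(\Pi_n)_{\rm ab}=\mathbb Z^{b_n}\oplus\Theta_n,\qquad \Theta_n\text{ finite}.$$
For each $n$, lift the images of a basis of $\mathbb Z^{b_n}$ to $U_n$. Let $U$ be the quotient of $R/[R,R]$ by the submodule generated by all these lifts.

The module $U$ has a finite filtration whose quotients are generated by images of the $\Theta_n$. It is thus annihilated by a positive integer, and is the direct sum of its primary components. Its $p$-primary component is generated by $t_p=\sum_n\dim(\Theta_n\otimes\mathbb F_p)$ elements. Adding generators belonging to different primes, we generate $U$ by $\max_pt_p$ elements. Hence $R/[R,R]$ is generated by $\sum b_n+\max_p t_p=M^-$ elements.

Conversely, Hopf's formula embeds $H_2(C)$ in the group of coinvariants $R/[F,R]$. So at least $M^-$ generators are needed.

**Part 3.** Let $Z\subset S^3$ be a regular neighbourhood of a component of some $K_J$. By Fox's re-embedding theorem [Fo], $Z$ can be embedded in $S^3$ so that the closure of its complement is a disjoint union of handlebodies. Let $g$ be their total genus.

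Alexander duality gives $b_1(Z)=g$. Also, $S^3$ is obtained from $Z$ by attaching $g$ two-handles and some three-handles, so $\operatorname{wt}(\pi_1Z)\le g$. Hence $M^{\rm wt}\le\sum_Jn_Jb_1(K_J)\le M^-$. Equality follows from part 1 and (1). ∎

## 5. Placing the hosts

For Theorem B we cannot pass to a finite cover, and the cochains $\varphi^\tau$ need not exist. This section supplies the replacement for Hall's theorem.

For a set $I$ of vertices put $\Omega_I=\prod_{i\in I}G_i$ and $\Omega_I^*=\prod_{i\in I}(G_i\setminus\{1\})$. A *box* is a set $\prod_{i\in I}\{1,g_i\}$ with $g\in\Omega_I^*$.

Call $Y\subset\Omega_I$ *peelable* if $|Y|=|\Omega_I^*|$ and $Y$ can be ordered so that each element lies in a box containing no later element. Two facts give us a supply of such sets.

- For $b\in G_i$, the set $G_i\setminus\{b\}$ is peelable. If $b\ne1$, list 1 first and use the box $\{1,b\}$ for it.
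- Suppose that $Y\subset\Omega_{I'}$ is peelable, and that $Y_u\subset\Omega_{I''}$ is peelable for each $u\in Y$. Then $\{(u,x):u\in Y,\ x\in Y_u\}$ is peelable in $\Omega_{I'\sqcup I''}$. Use the lexicographic order and products of boxes.

In particular, $\mathrm{Av}(b)=\{u:u_i\ne b_i\text{ for all }i\}$ is peelable for every $b\in\Omega_I$.

**Lemma 5.** *If $|I|\ge k\kappa$, then $\Omega_I$ contains $2^k$ pairwise disjoint peelable sets.*

*Proof.* By splitting $I$ into $k$ blocks and taking products, we reduce to $k=1$. For $q=2$, every singleton is peelable. For $q\ge3$ we use the hat-guessing strategy for complete bipartite graphs [BHKL, GG].

Write $I=I'\sqcup I''$ with $|I'|=q-1$. The set $\Omega_{I'}$ has at most $q^{q(q-1)}\le|I''|$ subsets of size $q$. Assign to each such subset $S$ its own coordinate $j(S)\in I''$. Choose $\beta:\Omega_{I'}\to\Omega_{I''}$ so that, for each $S$, the coordinate $\beta_{j(S)}$ maps $S$ onto $G_{j(S)}$.

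For $x\in\Omega_{I''}$, the set $\{u:x\in\mathrm{Av}(\beta(u))\}$ contains no such $S$, so it has at most $q-1$ elements. Choose $\alpha(x)\in\Omega_{I'}$ that agrees with each of them in some coordinate. Then
$$\{(u,x):u\in\Omega^*_{I'},\ x\in\mathrm{Av}(\beta(u))\}\quad\text{and}\quad\{(u,x):x\in\Omega^*_{I''},\ u\in\mathrm{Av}(\alpha(x))\}$$
are peelable and disjoint. ∎

Now let $\Omega_f=\Omega_{I_f}$ for $f=1,\dots,k$, where each $|I_f|\ge k\kappa$. An *$f$-box* in $\prod\Omega_f$ is a box in the $f$-th factor, with the other coordinates fixed. For a point $u$ of this product put $S(u)=\{f:u_f\in\Omega_f^*\}$.

Let $\Lambda$ be a finitely generated free abelian group with homomorphisms $\ell_1,\dots,\ell_k:\Lambda\to\mathbb Z$. Fix a prime $p$, and let $\operatorname{rk}(S)$ be the rank over $\mathbb F_p$ of the family $(\ell_f\bmod p)_{f\in S}$. Assume that
$$\operatorname{rk}(S)=|S|\ \Longrightarrow\ (\ell_f)_{f\in S}:\Lambda\to\mathbb Z^S\text{ is onto.} \tag{7}$$

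**Lemma 6.** *There is a linearly ordered set $H\subset\prod\Omega_f$, with labels $\varphi_w\in\Lambda$, such that:*

1. *$|H|=\sum_u\operatorname{rk}(S(u))$, where $u$ runs over $\prod\Omega_f$.*
2. *For every $w\in H$ there are an index $f$ and an $f$-box containing $w$ such that $\ell_f(\varphi_w)=1$, and $\ell_f(\varphi_{w'})=0$ for all later $w'\in H$ in this box.*

*Proof.* Put $n=2^k$. By Lemma 5, choose disjoint peelable sets $Y_{f,1},\dots,Y_{f,n}\subset\Omega_f$. Give the points of $Y_{f,c}$ colour $c$, and all remaining points colour 1. Let $\sigma(u)\in\mathbb Z/n$ be the sum of the colours of the coordinates of $u$.

We prove the assertion for the first $t$ factors and $t$ homomorphisms by induction on $t\le k$, for all $\Lambda$ satisfying (7). We add the requirement that, for any prescribed $s\in\mathbb Z/n$,
$$\sigma(H)\subset s+[1,2^t-1].$$
For $t=0$ take $H=\varnothing$. For $t\ge1$ put $a=2^{t-1}-1$ and $\Omega'=\Omega_1\times\dots\times\Omega_{t-1}$. A *slice* is a set $\Omega'\times\{x\}$, and its colour is that of $x$. By induction we can solve the problem for $\ell_1,\dots,\ell_{t-1}$ within any slice, with total colour sums in any prescribed interval of $a$ residues.

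*Case 1: $\ell_t\equiv0\pmod p$.* In each slice take a solution with sums in $s+[1,a]$, and list the slices one after another. Since $\operatorname{rk}(S\cup\{t\})=\operatorname{rk}(S)$, all requirements hold.

*Case 2: $\ell_t\not\equiv0\pmod p$.* By (7), there is $\psi\in\Lambda$ with $\ell_t(\psi)=1$. Put $\Lambda'=\ker\ell_t$, so that $\Lambda=\Lambda'\oplus\mathbb Z\psi$. The restrictions of $\ell_1,\dots,\ell_{t-1}$ to $\Lambda'$ have rank function $\operatorname{rk}'(S)=\operatorname{rk}(S\cup\{t\})-1$, and they satisfy (7). We take three kinds of points.

- **(a)** In each slice of colour less than $n$, a solution for $\Lambda$ with sums in $s+[1,a]$.
- **(b)** In each slice of colour $n$, a solution for $\Lambda'$ with sums in $s+[a+2,2a+1]$.
- **(c)** For each $u\in\Omega'$, the set $\{u\}\times Y_{t,c(u)}$, with all labels equal to $\psi$.

To define $c(u)$, let $E(u)$ be the cyclic interval of colours $c$ with $\sigma(u)+c\in s+[1,a]$. If $n\in E(u)$, put $c(u)=n$. Otherwise let $c(u)$ be the colour with $\sigma(u)+c(u)=s+a+1$. In both cases,
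$$c\in E(u),\ c<n\ \Longrightarrow\ c<c(u). \tag{8}$$

A point of kind (c) either has sum $s+a+1$, or lies in a slice of colour $n$ and has sum in $s+[1,a]$. Since $2a+1<n$, the three kinds are disjoint. All sums lie in $s+[1,2a+1]$, as required.

Put $\nu=|\Omega_t^*|$. Exactly $\nu$ slices have colour $n$, so
$$\begin{aligned}|H|&=\sum_{u\in\Omega'}\Big((|\Omega_t|-\nu)\operatorname{rk}(S(u))+\nu\operatorname{rk}'(S(u))+\nu\Big)\\&=\sum_{u\in\Omega'}\Big((|\Omega_t|-\nu)\operatorname{rk}(S(u))+\nu\operatorname{rk}(S(u)\cup\{t\})\Big).\end{aligned}$$
This is property 1.

Order $H$ by increasing colour of the slice. Within one colour, list first the sets (c), each in its peeling order. Then list the solutions (a) or (b), slice by slice, each in its own order.

For a point of kind (a) or (b), the box given by induction still works, because the points of kind (c) in its slice come earlier.

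For a point of kind (c) over $u$, use the $t$-box given by peelability. It contains no later point of kind (c). Its points of kind (a) come earlier, by (8). Its points of kind (b) have labels in $\ker\ell_t$. This proves property 2. ∎

## 6. Proof of Theorem B

We apply §2 to the cube complex $X$ of §4.

**Step 1: cochains.** For an open 2-cell $f$ of $L$, let $I_f$ be the set of vertices of $K$ in $f$, and $V_f$ the set of vertices in its closure. Orient the triangles of $f$ coherently and let $[f]$ be their sum. The cycle $\partial[f]$ is supported on $\bar f\setminus f$. This is a connected subgraph of $L^{(1)}$, being the image of the attaching map.

Each interior edge of $f$ lies in exactly two triangles, and the resulting dual graph is connected. Fix a spanning tree of it, the *dual tree*, and a triangle $\tau_f$ of $f$.

Let $\Lambda$ be the group of cochains $\varphi\in C^1(K;\mathbb Z)$ whose coboundary vanishes on all triangles other than the $\tau_f$. Put
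$$\ell_f(\varphi)=\delta\varphi(\tau_f)=\varphi(\partial[f]).$$
Every simplicial 1-cochain on $L^{(1)}$ extends to an element of $\Lambda$. Assign 0 to the interior edges outside the dual trees, and solve for the remaining values from the leaves towards $\tau_f$. With $p$ as in $(*)$, the number $\operatorname{rk}(S)$ is therefore the rank mod $p$ of the cycles $\partial[f]$, $f\in S$.

Suppose these cycles are independent mod $p$. Then $H_1(L^{(1)}\cup\bigcup_{f\in S}f)$ has no $p$-torsion, and by $(*)$ it has no torsion at all. So the cycles form a basis of a direct summand of $Z_1(L^{(1)})$, and hence of $C_1(L^{(1)})$. This proves (7).

For $v\in V$ put $T(v)=\{f:V_f\subset J(v)\}$. Every 2-cycle of $K$ mod $p$ is a combination of the chains $[f]$. Hence
$$\dim H_2(K_v;\mathbb F_p)=|T(v)|-\operatorname{rk}(T(v)). \tag{9}$$

**Step 2: deleted squares.** For each $v$ and $f$, choose a root of the dual tree of $f$. Take $\tau_f$ if $f\in T(v)$, and otherwise take a triangle not in $K_v$. For every non-root triangle $\tau\in K_v$ of $f$, let $e_v(\tau)$ be its edge leading towards the root, and delete the square $[v,e_v(\tau)]$. These squares are distinct, so
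$$|D|=c_3-\sum_v|T(v)|. \tag{10}$$

Remove from $K_v$ the open triangles $\tau_f$ with $f\in T(v)$. Then collapse the pairs $(\tau,e_v(\tau))$ in order of increasing distance from the roots. The result is $\Delta_v$. Thus $\Delta_v$ has the same components as $K_v$, and it contains $K_v\cap L^{(1)}$.

For $g\in V$ and $f\in T(g)$ put $B(g,f)=\{g\setminus\sigma:\sigma\subset V_f\}$. Consider the 3-cubes $[h,\tau]$ with $h\in B(g,f)$ and $\tau$ a triangle of $f$. We claim that, with their deleted faces as connecting cells, they form a tree of cells $\mathcal T(g,f)$.

The deleted faces in question are the squares $[h,e_h(\tau)]$, one for each of these cubes other than $[g,\tau_f]$. Such a square lies in $[h,\tau]$ and in exactly one other of these cubes, $[h',\tau']$. Here $\tau'$ is the other triangle on $e_h(\tau)$, and $J(h')=J(h)\cup\tau'$. Draw an arrow from the first cube to the second.

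Along an arrow, either the support grows, or $h$ stays fixed and the triangle moves towards the root. So there are no directed cycles. Every cube other than $[g,\tau_f]$ has exactly one outgoing arrow, and $[g,\tau_f]$ has none. This proves the claim.

The cubes of type $\tau_f$ in this tree partition $B(g,f)$. All our hosts will carry cochains from $\Lambda$, so the corner terms of the other cubes are trivial. Lemma 2 gives the following rule.

> **(R)** If $z_w^{\ell_f(\varphi_w)}=1$ in $Q$ for all but at most one $w\in B(g,f)$, then this holds for all $w\in B(g,f)$, and all deleted squares of $\mathcal T(g,f)$ have trivial twisted words.

**Step 3: hosts.** Write $v=(\rho,u)$, where $\rho$ lists the coordinates at the vertices lying in $L^{(1)}$, and $u\in\prod_f\Omega_{I_f}$. Call $f$ *active* for $\rho$ if $\rho_i\ne1$ for all $i\in V_f\setminus I_f$. Then $T(v)$ consists of the active elements of $S(u)$.

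For each $\rho$, apply Lemma 6 to the fibre over $\rho$, with $\ell_f$ replaced by 0 for inactive $f$. This replacement preserves (7). Let $H$ be the union of the resulting labelled sets. Then
$$|H|=\sum_v\operatorname{rk}(T(v)). \tag{11}$$

**Step 4: the presentation defines $C$.** We prove $z_w=1$ by induction on the size of the support of $\rho$, and within each fibre by induction along the order of Lemma 6.

For a host $w$, take the index $f$ and the $f$-box provided by that lemma. The cell $f$ is active, so this box is the intersection of the fibre with a set $B(g,f)$, where $g$ lies in the same fibre and $f\in T(g)$.

The points of $B(g,f)$ outside this fibre have $\rho$-part of smaller support, so their generators are already trivial. Within the box, earlier hosts have trivial generators, and later hosts $w'$ have $\ell_f(\varphi_{w'})=0$. As $\ell_f(\varphi_w)=1$, rule (R) gives $z_w=1$.

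Every deleted square $[h,e]$, with $e$ interior to $f$, belongs to some $\mathcal T(g,f)$. To obtain $g$, make the trivial coordinates of $h$ in $V_f$ nontrivial. By (R), its twisted word is trivial as well. Hence $Q=C$.

**Step 5: eliminating generators and counting.** For each host $w$ there is an active $f$ with $\varphi_w(\partial[f])=1$. The connected graph $\bar f\setminus f$ lies in $\Delta_w$, so $\varphi_w$ takes the value 1 on a loop in $\Delta_w$.

Apply Lemma 4 to all $v$ in order of increasing support size. This eliminates everything except the $N$ root generators, and it preserves $\chi(\mathcal P)$. Let $M$ be the number of relators that remain. By (2), (9)–(11) and (4),
$$1-N+M=\chi(X)+\sum_v\big(|T(v)|-\operatorname{rk}(T(v))\big)=\chi(X)+\dim H_3(X;\mathbb F_p).$$
Since $H_1(X)\cong\mathbb Z^N$, the right-hand side equals $1-N+\dim(H_2(X)\otimes\mathbb F_p)$. Thus $M\le M^-$, and (1) forces $M=M^-$.

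Finally, if $H^2(L;\mathbb Z)=0$, then all $H_2(K_v;\mathbb F_p)$ vanish. So $\chi(\mathcal P)=\chi(X)$, and the presentation is aspherical by Lemma 3. ∎
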